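# The Limits of Two Passes for Maximum Matching in the Data Stream Model

Claude

*Autonomous unpublished manuscript*

## Abstract

The greedy $1/2$-approximation was recently shown to be optimal among single-pass semi-streaming algorithms for maximum matching. Two passes are much less understood: the best published algorithm has ratio $2-\sqrt2\approx0.586$, while the best impossibility result is $8/9\approx0.889$. We show that no two-pass semi-streaming algorithm beats $1/(3-2^{3/4})<0.7587$. The bound is unconditional, and it holds for randomized algorithms on bipartite graphs with the same edge order in both passes. The proof extends to every constant number of passes, and gives $0.8718$ for three.

We also determine the power of two-pass algorithms that spend their first pass computing a maximal matching. Their optimal ratio is exactly $2-\sqrt2$; the previous impossibility result for them was $2/3$. Hence, any improvement over $2-\sqrt2$ must use the first pass differently.

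## 1 Introduction

A semi-streaming algorithm reads the edges of an $n$-vertex graph in an adversarial order, makes one or more passes, and uses $O(n\operatorname{polylog}n)$ bits of memory. Feigenbaum et al. [10] introduced this model and noted that a greedy maximal matching is a $1/2$-approximation. Assadi, Jiang and Xiang [2, 3] recently proved that one pass cannot do better. Two is therefore the smallest number of passes for which the optimal ratio is unknown.

Konrad, Magniez and Mathieu [18] showed that a second pass does help, and later work raised the ratio to $2-\sqrt2$ [6, 17, 19]. These algorithms compute a maximal matching in the first pass and augment it in the second. Feldman and Szarf [11] call such algorithms *maximal-matching-first* (MMF). They argued that progress will require leaving this class, and designed the first non-MMF algorithms. Their argument raises two questions. How much can an MMF algorithm achieve, and how much can be gained by abandoning the restriction?

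Konrad and Naidu bounded the ratio of two-pass MMF algorithms by $2/3$ [19], and that of all two-pass algorithms by $8/9$ [20]. We answer the first question exactly and substantially narrow the second; see Table 1.

**Table 1.** Approximation ratios for bipartite graphs. The impossibility results also apply to triangle-free and general graphs.

| Algorithms | Best published ratio | Previous impossibility | This paper |
|---|---|---|---|
| Two passes, MMF | $2-\sqrt2$ [17, 19] | $2/3$ [19] | $2-\sqrt2$ (Theorem 1.3) |
| Two passes | $2-\sqrt2$ [17, 19] | $8/9$ [20] | $0.7587$ (Theorem 1.1) |
| Three passes | $5/8$ [21] | a constant below $1$ [22] | $0.8718$ (Theorem 1.2) |

**Theorem 1.1.** *For every constant $\varepsilon>0$, no two-pass semi-streaming algorithm finds a $\left(\frac1{3-2^{3/4}}+\varepsilon\right)$-approximate matching with probability at least $\varepsilon$ in every bipartite graph.*

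This is the case $k=2$ of a more general theorem. Define
$$f(a)=\frac{a2^a}{(1-a)2^a-(1-2a)},\qquad \rho_1=\frac12,\qquad \rho_{k+1}=f(\rho_k/2).$$
Then $\rho_2=1/(3-2^{3/4})$ and $\rho_3<0.8718$. Every $\rho_k$ is below $1$, since $f(a)<1$ for $0<a<1/2$.

**Theorem 1.2.** *For every $k\ge2$ and $\varepsilon>0$ there is a constant $c$ such that the following holds for all large $n$. A $k$-pass algorithm that finds a $(\rho_k+\varepsilon)$-approximate matching with probability at least $\varepsilon$ in every $n$-vertex bipartite graph uses more than $n\cdot2^{\log n/(\log\log n)^c}$ bits.*

For the next theorem we use the class considered in [19]: the first pass runs the greedy algorithm and retains only its matching, and the second pass is unrestricted.

**Theorem 1.3.** *For every constant $\varepsilon>0$, no two-pass semi-streaming MMF algorithm finds a $(2-\sqrt2+\varepsilon)$-approximate matching with probability at least $\varepsilon$ in every bipartite graph.*

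Theorem 1.3 matches the algorithms of [17, 19]. For unrestricted two-pass algorithms we do not close the gap.

Our hard instances consist of stages. Each stage presents many blocks of edges, and only later edges reveal which block is special. The other blocks are decoys. An algorithm can store decoy edges, so these edges must have a small vertex cover. To withstand another pass, one replaces the edges of an outer instance by independent inner instances that withstand one pass fewer. Two points govern how we do this.

- We use the optimal single-pass construction only at the innermost level. Its special blocks contain many edges outside the intended matching, which a second pass would discover. For the outer levels we use a layered construction, in which a vertex belongs to at most one special block.
- If the outer decoys and the inner instances are covered separately, the resulting two-pass bound is about $0.795$. Our main idea is to make the inner covers of *later* stages also cover the outer decoys of *earlier* stages. For this, all decoy neighbors of a vertex must play the same role in the same inner sample. Such sharing makes the sample easier to learn. We compensate by giving every stage its own scale, with enough blocks to hide samples that are shared across all earlier scales.

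### 1.1 Related Work

Single-pass lower bounds progressed through the ratios $2/3$ [13], $1-1/e$ [15], $1/(1+\ln2)$ [16] and $0.558$ [2] before reaching $1/2$ [3]. The first multi-pass bounds for constant ratios assumed the existence of dense Ruzsa–Szemerédi graphs [1, 5]. Konrad and Naidu [20] avoided this assumption for two passes. Liu, Naidu, Nguyen and Sundaresan [22] showed unconditionally that a $(1-\varepsilon)$-approximation needs $\Omega(\log(1/\varepsilon))$ passes.

Several of our ingredients come from earlier work.

- Lemma 2.2 is a version of the Ruzsa–Szemerédi constructions of [12, 13].
- Nested constructions appear in [4, 20, 22], and Section 3 adapts the usual argument for tree pointer jumping [7, 14].
- The delayed random walks of Section 4 are due to Assadi, Jiang and Xiang [3], and the passage from labels to streams follows their blueprint framework [2]. We need an asymmetric version with an explicit cover, so we include proofs.
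- The layers of Section 5 follow Epstein et al. [9] and Kapralov [16]. Indeed, $f(a)\to1/(1+\ln2)$ as $a\to0$.

## 2 Preliminaries

We allow an algorithm unlimited computation and free random bits, and charge only for its $s$-bit memory state. The order of the edges is the same in every pass. The output is determined by the final state; this is without loss of generality, since a matching takes $O(n\log n)$ bits. We write $[C]=\{1,\dots,C\}$ and identify $[C]$ with $\mathbb Z_C$ when convenient.

An *instance* is a random stream of the edges of a simple bipartite graph, together with a random function $y$ from the vertices to $[0,1]$. The vertex set is fixed, and both sides have the same size $m$. The function $y$ is used only in the analysis. An edge $uv$ is *covered* if $y(u)+y(v)\ge1$, and *exposed* otherwise. Summing over the covered edges of a matching gives the following.

**Observation 2.1.** *The size of a matching is at most $\sum_v y(v)$ plus the number of its exposed edges.*

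The next lemma supplies many labelings, each of which can be shifted while the others are mostly left unchanged.

**Lemma 2.2.** *Fix $C\ge2$ and $\eta\in(0,1)$. For every $d$ there are an abelian group $X$ with $\log|X|=O(\log d\log\log d)$, elements $v_1,\dots,v_d\in X$, and maps $\ell_1,\dots,\ell_d\colon X\to\mathbb Z_C$ with these properties.*

1. *$\ell_j(x+v_j)=\ell_j(x)+1$ for all $x$. In particular, $\ell_j$ takes all values equally often.*
2. *Call $x$ **$j$-stable** if $\ell_j(x+iv_{j'})=\ell_j(x)$ for all $j'\ne j$ and $i\in[C]$. For every $j$, at most an $\eta$ fraction of $X$ is not $j$-stable.*
3. *The elements $iv_j$, for $i\in[C]$ and $j\in[d]$, are distinct and nonzero.*

*Proof.* By Hoeffding's inequality, for some $D=O(\log d)$ with $D\ge3$ there are $v_1,\dots,v_d\in\{\pm1\}^D$ whose pairwise inner products have absolute value at most $\eta D/(2C)$. Let $X=\mathbb Z_{CD}^D$ and
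$$\ell_j(x)=\left\lfloor\frac{\langle v_j,x\rangle\bmod CD}{D}\right\rfloor.$$
The first property follows from $\langle v_j,v_j\rangle=D$. Adding $iv_{j'}$ changes $\langle v_j,x\rangle$ by at most $\eta D/2$. This inner product is uniform modulo $CD$ for uniform $x$, which gives the second property. The third holds because the entries of $iv_j$ are $\pm i$ and $2C<CD$. ∎

## 3 Nested Instances

This section contains the only information-theoretic argument of the paper. It shows that $k$ passes find few exposed edges in an instance with $k$ levels of nesting.

Fix an integer $K$. The *nested instance of depth $0$* has two copies of $\mathbb Z_K$ as its sides. It draws a uniform *symbol* $\zeta\in\mathbb Z_K$, has the $K$ edges $(h,h+\zeta)$, and has $y\equiv0$.

A *nested instance of depth $k\ge1$* has a sequence of *stages*. Stage $\tau$ is specified by integers $d_\tau$ and $w_\tau$, a finite set $I_\tau$ of *islands*, and a nested instance $H_\tau$ of depth $k-1$ with side size $m_\tau$. We draw a uniform *index* $J_\tau\in[d_\tau]$, and a sample $H_{\tau,j,\iota}$ of $H_\tau$ for every $(j,\iota)\in[d_\tau]\times I_\tau$. All these draws are independent. We require the following.

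- **(N1)** The edges of stage $\tau$ are obtained by embedding at most $w_\tau$ copies of each $H_{\tau,j,\iota}$ into the vertex set. The embeddings depend only on $\tau,j,\iota$ and $J_1,\dots,J_{\tau-1}$.
- **(N2)** Every exposed edge is a copy of an exposed edge of some $H_{\tau,J_\tau,\iota}$.

Each edge thus has a sequence $(\tau_1,\dots,\tau_k)$ of stages, listed from the outermost level inward. The edges with a given sequence form a *segment*. The stream lists the segments lexicographically, and uses a fixed order within each segment.

Two more definitions control the sizes. In both, the recursive condition applies only when $k\ge2$.

- The instance is **$\Gamma$-light** if, for every $\tau$, we have $w_\tau|I_\tau|m_\tau\le\Gamma m$ and $H_\tau$ is $\Gamma$-light.
- The instance is **$S$-wide** if, for every $\tau$, we have $d_\tau|I_\tau|\ge Sm$ and $H_\tau$ is $S_\tau$-wide for some $S_\tau$ with $S_\tau m_\tau|I_\tau|\ge Sm$.

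**Lemma 3.1.** *Consider a $\Gamma$-light, $S$-wide nested instance of depth $k$ with at most $P$ segments. The expected number of exposed edges in a matching output by a deterministic $k$-pass algorithm with $s$ bits of memory is at most*
$$P\,\Gamma^k m\left(\frac1K+k\sqrt{\frac{k(k+1)s}{Sm}}\right).$$

*Proof.* Fix a segment $(\tau_1,\dots,\tau_k)$. Write $d_r,I_r,w_r$ for the parameters of stage $\tau_r$ at level $r$ along this segment.

A *node of level $r$*, for $r\in[k+1]$, is a sequence $(j_1,\iota_1,\dots,j_{r-1},\iota_{r-1})$. It names a sample of depth $k-r+1$. Its *value* is the index of stage $\tau_r$ in this sample if $r\le k$, and the symbol of the sample if $r=k+1$. We condition on all random choices other than the values of nodes. These values remain independent and uniform.

*A communication protocol.* Divide the stream among $k+1$ players. Player $k+1$ gets everything up to the end of the segment. For $r\le k$, player $r$ gets the segments that agree with ours in the first $r-1$ positions and are larger in position $r$. By (N1), the edges of player $r$ are determined by the values of the level-$r$ nodes, which we regard as that player's input.

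The algorithm gives a protocol with $k$ rounds. In each round the players speak in the order $k+1,k,\dots,1$, and each sends $s$ bits. The inputs are initially independent. Given any prefix of the transcript they remain independent, and the distribution of an input changes only when its owner speaks.

For $r\le k$, let $\Pi_r$ be the transcript just before player $r$ speaks in round $r$. Let $\Pi_{k+1}$ be the full transcript. For a level-$r$ node $\nu$, let $\Delta(\nu)$ be the total variation distance between the uniform distribution and the distribution of the value of $\nu$ given $\Pi_r$.

Player $r+1$ sends no message that is in $\Pi_{r+1}$ but not in $\Pi_r$. Hence, for nodes of level $r+1$, the quantity $\Delta(\nu)$ is already determined by $\Pi_r$. Pinsker's inequality, and the superadditivity of divergence from a product distribution [8], give
$$\mathbb E\sum_{\nu\text{ of level }r+1}\Delta(\nu)^2\le H(\Pi_r)\le k(k+1)s.\tag{1}$$

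*Following the indices.* Choose independent uniform islands $\iota_r\in I_r$. Let $\nu_1$ be the empty sequence, and let $\nu_{r+1}=(\nu_r,\operatorname{value}(\nu_r),\iota_r)$. Put $e_r=\mathbb E\,\Delta(\nu_r)$. Player $1$ has not spoken in $\Pi_1$, so $e_1=0$.

The node $\nu_r$ depends only on the chosen islands and on the inputs of players $1,\dots,r-1$. Thus, given $\Pi_r$ and $\nu_r$, its value is within $\Delta(\nu_r)$ of uniform. Replacing this value by an independent uniform $j\in[d_r]$ yields
$$e_{r+1}\le e_r+\mathbb E\,\Delta(\nu_r,j,\iota_r).$$
Given all the inputs, the node $(\nu_r,j,\iota_r)$ is uniform over $d_r|I_1|\cdots|I_r|$ distinct nodes. This number is at least $Sm$ because the instance is $S$-wide. By (1) and the Cauchy–Schwarz inequality, the last expectation is at most $\sqrt{k(k+1)s/(Sm)}$. Therefore,
$$e_{k+1}\le k\sqrt{\frac{k(k+1)s}{Sm}}.$$

*Counting output edges.* Condition on the full transcript and on the inputs of players $1,\dots,k$. This fixes the output, which we take to be empty if its pairs are not vertex disjoint.

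A level-$(k+1)$ node $\nu$ has at most $w=w_1\cdots w_k$ embedded copies, and their locations do not depend on its symbol. The output contains at most $K$ pairs between the two sides of each copy. Each such pair is an edge of that copy for exactly one value of the symbol. So, in expectation, the output contains at most $wK(1/K+\Delta(\nu))$ edges of these copies.

By (N2), every exposed edge of the segment comes from a node that equals $\nu_{k+1}$ for some choice of islands. Lightness gives $wK|I_1|\cdots|I_k|\le\Gamma^km$. The segment therefore contributes at most $\Gamma^km(1/K+e_{k+1})$ in expectation. Summing over the segments proves the lemma. ∎

## 4 An Instance of Depth One

We now construct the innermost instance. Throughout this section, $a,b\in(0,1)$ satisfy $\sqrt a+\sqrt b=1$, and $\delta>0$ is a constant. We first work with vertex labels, adapting the random walks of [3].

**Lemma 4.1.** *There are a set $\Lambda=\mathbb Z_C^Q$, functions $\kappa_1,\kappa_2\colon\Lambda\to\{0,1\}$, and a matching $\mathcal M$ between two copies of $\Lambda$ with these properties.*

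1. *The averages of $\kappa_1$ and $\kappa_2$ are at most $a+\delta$ and $b+\delta$, and $|\mathcal M|\ge(1-\delta)|\Lambda|$.*
2. *Every $(\alpha,\beta)\in\mathcal M$ is assigned a **time** $p\in[Q]$ such that $\kappa_1(\alpha_{<p},z)+\kappa_2(\beta_{<p},z)\ge1$ for all $z\in\mathbb Z_C^{Q-p+1}$.*
3. *If $a=1/2$, then $\kappa_1(\lambda)+\kappa_1(\lambda+\chi)\ge1$ for all $\lambda$, where $\chi=(0,1,\dots,1)$.*

*Proof.* Choose a large integer $H$, and put $A=\lceil a(H+1)\rceil$ and $B=\lceil b(H+1)\rceil$. Consider simple random walks on $\{0,\dots,H\}$ that start at $A$ and at $B$, and are absorbed at both ends. Let $Y_1$ and $Y_2$ be their maxima.

By the gambler's ruin formula, $\Pr[Y_1\ge h]=\min\{1,A/h\}$ for $h\in[H]$, and similarly for $Y_2$. For $0\le h<H$, the Cauchy–Schwarz inequality gives
$$\frac A{h+1}+\frac B{H-h}\ge\frac{(\sqrt A+\sqrt B)^2}{H+1}\ge1.$$
Thus $\Pr[Y_1\le h]\le\Pr[Y_2\ge H-h]$ for every $h$. So there is a coupling $\mu$ of $Y_1$ and $Y_2$ supported on pairs whose sum is at least $H$.

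Choose $T$ such that each walk is absorbed within $T$ moves with probability at least $1-\delta/4$. Call a walk *short* if this happens. Let $C$ be a sufficiently large even integer, and let $Q=C+T+1$.

A label $\lambda\in\Lambda$ defines two walks, which start at $A$ and $B$. Both stand still up to step $\lambda_1\in[C]$. At a later step $q$, the first moves by $(-1)^{\lambda_q}$ and the second by $-(-1)^{\lambda_q}$, unless already absorbed. Set $\kappa_i(\lambda)=0$ if walk $i$ is at $0$ after step $Q$, and $\kappa_i(\lambda)=1$ otherwise. The averages are at most $A/H+\delta/4$ and $B/H+\delta/4$, which suffices for large $H$.

We use the following fact twice. *Two walks whose positions sum to at least $H$, and which move in opposite directions, cannot both end at $0$.* Indeed, their sum is constant until the first absorption, and at that moment one of them is at $H$. Property 3 follows, since adding $\chi$ reverses all moves and $2A\ge H$ when $a=1/2$.

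The *peak step* of a walk is the first step $t\ge\lambda_1$ after which it is at its maximum. The delay $\lambda_1$ is uniform. Hence, for every $t\in\{T+1,\dots,C\}$, the fraction of labels whose $i$-th walk is short, has maximum $h$, and has peak step $t$ equals $\Pr[\text{short},\,Y_i=h]/C$.

Define
$$\mu'(h,h')=\mu(h,h')\cdot\Pr[\text{short}\mid Y_1=h]\cdot\Pr[\text{short}\mid Y_2=h'].$$
Its total mass is at least $1-\delta/2$, and its marginals are at most $\Pr[\text{short},\,Y_i=h]$. For every $h,h'$ and $t\in\{T+1,\dots,C\}$, we can therefore match $\lfloor\mu'(h,h')|\Lambda|/C\rfloor$ pairs $(\alpha,\beta)$ of the following kind, with no label used twice on either side. The first walk of $\alpha$ has maximum $h$, the second walk of $\beta$ has maximum $h'$, and both are short and have peak step $t$. Assign these pairs the time $t+1$. Then
$$|\mathcal M|\ge(1-T/C)(1-\delta/2)|\Lambda|-(H+1)^2C\ge(1-\delta)|\Lambda|.$$
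After step $t$, both delays have ended and the positions sum to at least $H$. A common suffix $z$ moves the walks in opposite directions, so the above fact gives Property 2. ∎

We next turn the labels into a stream. Given $K$ and $S$, apply Lemma 2.2 with the above $C$, with $\eta=\delta/Q^2$, and with $d=SK$.

> **Construction 1.**
>
> Let $\Xi$ be the set of arrays $\xi=(\xi_{p,q})_{1\le p\le q\le Q}$ with entries in $X$. Each side is a copy of $\Xi\times\mathbb Z_K$. There are $Q$ stages, with indices $J_1,\dots,J_Q\in[d]$. The label $\lambda(\xi)\in\Lambda$ is given by
> $$\lambda_q(\xi)=\sum_{p\le q}\ell_{J_p}(\xi_{p,q}).$$
>
> The islands of stage $p$ are the pairs $(\Delta,\xi)\in[C]^Q\times\Xi$. An island is *active* if some $(\alpha,\beta)\in\mathcal M$ of time $p$ has $\alpha_{<p}=\lambda_{<p}(\xi)$ and $\beta-\alpha\equiv\Delta$.
>
> For every active island and every $j\in[d]$, form $\xi'$ from $\xi$ as follows. Add $\Delta_qv_{J_q}$ to entry $(q,q)$ for each $q<p$, and add $\Delta_qv_j$ to entry $(p,q)$ for each $q\ge p$. Embed the corresponding depth-$0$ sample between $\{\xi\}\times\mathbb Z_K$ on the first side and $\{\xi'\}\times\mathbb Z_K$ on the second.
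>
> On the second side, set $y(\xi,h)=\kappa_2(\lambda(\xi))$. On the first side, set $y(\xi,h)=\kappa_1(\lambda(\xi))$ if every $\xi_{p,q}$ is $J_p$-stable, and $y(\xi,h)=1$ otherwise.

**Lemma 4.2.** *Construction 1 is a $|\Lambda|$-light, $S$-wide nested instance of depth $1$. It always has a matching of size at least $(1-\delta)m$, and the averages of $y$ on its sides are at most $a+2\delta$ and $b+2\delta$. For fixed $K$, it satisfies $\log m=O(\log S\log\log S)$.*

*Proof.* The prefix $\lambda_{<p}$ depends only on $J_1,\dots,J_{p-1}$, so (N1) holds with $w_p=1$. The difference $\xi'-\xi$ determines $p$, which is its last nonzero row. It then determines $j$ and $\Delta$ by Property 3 of Lemma 2.2. Hence the graph is simple. Lightness, wideness and the size bound follow from $m=K|\Xi|$ and $|I_p|=|\Lambda||\Xi|$.

Given the indices, $\lambda(\xi)$ is uniform for uniform $\xi$. At most a $Q^2\eta=\delta$ fraction of the arrays have an unstable entry. This gives the bounds on the averages.

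Suppose that $j=J_p$. Then $\lambda(\xi')=\lambda(\xi)+\Delta$, and for fixed $\Delta$ the map $\xi\mapsto\xi'$ is a translation. So, for every $(\alpha,\beta)\in\mathcal M$ of time $p$, these edges perfectly match the first-side vertices labeled $\alpha$ to the second-side vertices labeled $\beta$. Together they form the required matching.

Now suppose that $j\ne J_p$. If $\xi$ has an unstable entry, the edges are covered. Otherwise, for a pair $(\alpha,\beta)$ that makes the island active, we have $\lambda(\xi)=(\alpha_{<p},z)$ and $\lambda(\xi')=(\beta_{<p},z)$ with the same $z$. The edges are covered by Property 2 of Lemma 4.1. This proves (N2). ∎

## 5 Lower Bound for Two or More Passes

This section proves Theorem 1.2, and with it Theorem 1.1. Call an instance an **$(a,\delta)$-instance** if it always has a matching of size at least $(1-\delta)m$ and the average of $y$ on each side is exactly $a$. Upper bounds on the averages suffice for this, since increasing $y$ cannot expose an edge.

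**Lemma 5.1.** *For every $k\ge1$ and every sufficiently small $\delta>0$ there are constants $P,\Gamma,c_0$ with the following property. For every $K$ and all sufficiently large $S$, there is a nested $(\rho_k/2+\delta,\delta)$-instance of depth $k$ that is $\Gamma$-light and $S$-wide, has at most $P$ segments, and satisfies $\log m\le\log S\,(\log\log S)^{c_0}$.*

For $k=1$, this is Lemma 4.2 with $a=b=1/4$ and with $\delta/2$ in place of $\delta$. For the induction step, suppose we have nested $(a,\delta')$-instances of depth $k$, where $0<a<1$. We call them the *inner* instances and use them to build an instance of depth $k+1$.

Let $C$ and $L$ be large constants, with $L$ even. Put $q=1-1/C$, and let $T$ be the largest integer with $q^T\ge1/2$. The stages are the pairs $\tau=(g,t)\in[L]\times[T]$, in lexicographic order.

**Coordinates.** We build a product set $\Omega$ one stage at a time. Suppose the coordinates introduced before stage $\tau$ have $N_\tau$ possible joint values, and put $S_\tau=SLCN_\tau$.

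Let $H_\tau$ be an $S_\tau$-wide inner instance, and identify each of its sides with $[m_\tau]$. Apply Lemma 2.2 with $C$, $\eta=1/C$ and $d_\tau=S_\tau m_\tau$ to get a group $X_\tau$. Stage $\tau$ contributes three coordinates,
$$(z,x,i)\in[m_\tau]\times X_\tau\times[C].$$
After stage $(g,T)$ we add one further coordinate $\pi_g\in[(C-1)^T]$. When discussing stage $\tau$, we write a point of $\Omega$ as $(\omega_-,z,x,i,\omega_+)$, where $\omega_-$ and $\omega_+$ collect the earlier and later coordinates.

**Vertices.** The vertex set consists of layers $V_1,\dots,V_L$, each a copy of $\Omega$. The odd layers form one side and the even layers form the other, so $m=L|\Omega|/2$.

A vertex of $V_g$ *dies* at the first stage $\tau=(g,t)$ whose $x$-coordinate satisfies $\ell_{J_\tau}(x)=0$. If there is no such stage, it is a *survivor*.

Fix disjoint sets $R_1,\dots,R_T\subseteq[(C-1)^T]$ with $|R_t|=C^{T-t}(C-1)^{t-1}$. They exist because their sizes sum to $C^T-(C-1)^T\le(C-1)^T$. Their densities are
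$$f_t=q^{t-1-T}/C.$$
For $g\ge2$, a survivor of $V_{g-1}$ with $\pi_{g-1}\in R_t$ is *called* at stage $(g,t)$. Our intention is to match the vertices called at a stage to those that die at it.

Fix $\tau=(g,t)$ with $g\ge2$. The vertices of $V_g$ that have not died before $\tau$ are those whose $\omega_-$ lies in a set $A_\tau$ of density $q^{t-1}$. The vertices called at $\tau$ are those of $V_{g-1}$ whose $\omega_-$ lies in a set $B_\tau$ of density $q^Tf_t=q^{t-1}/C$. Both sets depend only on earlier indices. Fix a bijection
$$\psi_\tau\colon B_\tau\times[C]\to A_\tau$$
that also depends only on these indices.

> **Construction 2.**
>
> The islands of stage $\tau$ are the pairs $\iota=(x,\omega_+)$. Stages with $g=1$ have no edges.
>
> For $g\ge2$, consider $j\in[d_\tau]$ and an island $\iota=(x,\omega_+)$. Let $i'\in[C]$ be the number satisfying $\ell_j(x)+i'\equiv0\pmod C$. For every $(\omega_-,i)\in B_\tau\times[C]$, embed a copy of $H_{\tau,j,\iota}$ in which an inner edge $(z,z')$ joins
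> $$(\omega_-,\,z,\,x,\,i,\,\omega_+)\in V_{g-1}\quad\text{to}\quad\big(\psi_\tau(\omega_-,i),\,z',\,x+i'v_j,\,i',\,\omega_+\big)\in V_g.$$

We call the copies with $j=J_\tau$ *special*.

**Observation 5.2.** *The graph is simple and satisfies (N1). For $g\ge2$, the special copies of stage $(g,t)$ partition the vertices that are called or die at this stage. The graph has a matching of size at least $(1-\delta')(1-O(1/C+1/L))m$.*

*Proof.* An edge determines its stage through its called endpoint. It determines $j$ through the difference $i'v_j$, and then its called endpoint determines the copy. Simplicity follows, and (N1) holds with $w_\tau=N_\tau$.

For $j=J_\tau$, the map $x\mapsto(x+i'v_j,i')$ is a bijection from $X_\tau$ to $\ell_j^{-1}(0)\times[C]$. Since $\psi_\tau$ is also a bijection, the partition claim follows.

A vertex cannot both die and be called, and it does either at most once. Hence all the special copies are vertex disjoint. Their inner matchings together have size at least $(1-\delta')(L-1)(1-q^T)|\Omega|$, and $q^T=1/2+O(1/C)$. ∎

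**The cover.** We define $y$ from the last stage backward. Survivors that are never called get the value $1$. Vertices that die in $V_1$ are isolated, and get the value $0$.

Consider $\tau=(g,t)$ with $g\ge2$. The values of the vertices of $V_g$ that have not died by the end of $\tau$ are already defined. We verify below that these values depend on the vertex only through $\omega_+$, and we denote them by $F_\tau(\omega_+)$.

Take a special copy on island $(x,\omega_+)$, and let $\kappa$ be the function $y$ of its inner sample. Call $x$ *good* if it is $J_\tau$-stable and $\ell_{J_\tau}(x)\ne0$. For the vertices of this copy, set
$$y(\text{dying vertex with inner coordinate }z')=F_\tau(\omega_+)\,\kappa(z'),\tag{2}$$
$$y(\text{called vertex with inner coordinate }z)=\begin{cases}1-F_\tau(\omega_+)\,(1-\kappa(z))&\text{if $x$ is good,}\\1&\text{otherwise.}\end{cases}\tag{3}$$

All copies on the same island use the same inner sample, so neither value depends on $\omega_-$. This justifies the definition of $F_\tau$ inductively. A vertex that outlives stage $\tau$ later dies, is later called, or is never called. Which of these happens, and at which stage, is decided by coordinates in $\omega_+$. Its value then depends only on coordinates of that stage and beyond.

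**Lemma 5.3.** *Construction 2 satisfies (N2).*

*Proof.* Consider an edge of stage $\tau$ on island $(x,\omega_+)$, and abbreviate $F=F_\tau(\omega_+)$. If $x$ is not good, the called endpoint has value $1$. So assume that $x$ is good.

Suppose that $j\ne J_\tau$. Stability gives $\ell_{J_\tau}(x+i'v_j)=\ell_{J_\tau}(x)\ne0$. The endpoint in $V_g$ therefore outlives the stage and has value $F$. The called endpoint has value at least $1-F$, so the edge is covered.

Suppose that $j=J_\tau$. By (2) and (3), the two values sum to $1-F+F(\kappa(z)+\kappa(z'))$. This is at least $1$ whenever the inner edge is covered. ∎

**Lemma 5.4.** *As $C,L\to\infty$, the average of $y$ on each side tends to $f(a)/2$, uniformly in $K$, $S$ and the random choices.*

*Proof.* For $g\ge2$, let $\varphi_{g,t}$ be the average of $F_{(g,t)}$, and let $\varphi_{g,0}$ be the average of $y$ over $V_g$. For every $g$, let $\sigma_g$ be the average of $y$ over the survivors of $V_g$. Thus $\sigma_L=1$, and $\sigma_g=\varphi_{g,T}$ for $g\ge2$.

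Among the vertices alive before stage $(g,t)$, a fraction $q$ outlive it and have average value $\varphi_{g,t}$. The others die, and by (2) have average value $a\varphi_{g,t}$.Ilustrating the gain from the inner cover, the dying vertices thus contribute to the average. With $\theta=1-(1-a)/C$, we get
$$\varphi_{g,t-1}=\theta\varphi_{g,t},\qquad\text{and hence}\qquad\varphi_{g,t}=\theta^{T-t}\sigma_g.$$

At most a $2/C$ fraction of the positions $x$ are not good. By (3), the vertices called at $(g,t)$ have average value $1-(1-a)\varphi_{g,t}+O(1/C)$. They form an $f_t$ fraction of the survivors of $V_{g-1}$, and the uncalled survivors have value $1$. Therefore,
$$\sigma_{g-1}=1-\gamma_C\,\sigma_g+O(1/C),\qquad\text{where}\quad\gamma_C=(1-a)\sum_{t=1}^Tf_t\,\theta^{T-t}.$$

As $C\to\infty$, we have $T/C\to\ln2$ and $\theta^T\to2^{a-1}$. The last sum is a Riemann sum, so
$$\gamma_C\to\gamma:=(1-a)\int_0^{\ln2}e^{u}\,e^{-(1-a)u}\,du=\frac{(1-a)(2^a-1)}a.$$
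Since $2^a-1\le a$, we have $\gamma<1$, and the recurrence is a contraction for large $C$. It follows that
$$\left|\sigma_g-\frac1{1+\gamma}\right|\le\gamma_C^{\,L-g}+o(1),$$
where the $o(1)$ term vanishes as $C\to\infty$. The geometric terms and the layer $V_1$ change the average on a side by $O(1/L)$. So both averages tend to $2^{a-1}/(1+\gamma)=f(a)/2$. ∎

*Proof of Lemma 5.1.* It remains to assemble the step from $k$ to $k+1$. Given $\delta$, choose $\delta'\le\delta/2$ small enough that $a=\rho_k/2+\delta'$ satisfies $f(a)/2\le\rho_{k+1}/2+\delta/2$. Then choose $C$ and $L$ large. Observation 5.2 and Lemmas 5.3 and 5.4 give a nested $(\rho_{k+1}/2+\delta,\delta)$-instance, after raising $y$.

For every stage we have $|\Omega|=CN_\tau m_\tau|I_\tau|$. Consequently,
$$w_\tau|I_\tau|m_\tau=|\Omega|/C\le m\qquad\text{and}\qquad d_\tau|I_\tau|=S_\tau m_\tau|I_\tau|=SL|\Omega|\ge Sm.$$
The instance is thus $S$-wide, and it inherits the lightness of the inner instances. The number of segments grows by a factor of at most $LT$, which is independent of $K$ and $S$.

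Finally, each stage multiplies $\log(SN_\tau)$ by at most a fixed power of $\log\log(SN_\tau)$. There are constantly many stages, so the size bound holds with a larger $c_0$. ∎

*Proof of Theorem 1.2.* Choose $\delta<\varepsilon$ small enough that $(\rho_k+3\delta)/(1-\delta)<\rho_k+\varepsilon$. Take $P,\Gamma,c_0$ from Lemma 5.1, and then fix $K\ge2P\Gamma^k/\delta^2$. Set
$$c=c_0+1,\qquad S=\left\lceil2^{2\log n/(\log\log n)^c}\right\rceil.$$
For large $n$, the instance of Lemma 5.1 has at most $n$ vertices. Appending a dummy last coordinate to $\Omega$ multiplies $m$ and every $|I_\tau|$ by the same factor, and preserves all the other properties. We may therefore assume that $n/4\le m\le n/2$. We add isolated vertices to reach exactly $n$.

Suppose an algorithm with $s\le n\sqrt S$ bits succeeds with probability at least $\varepsilon$ on every input. Some fixing of its random bits succeeds with probability at least $\varepsilon$ on our instance. Since $s/(Sm)\to0$, Lemma 3.1 bounds its expected number of exposed output edges by $\delta^2m$ for large $n$.

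By Markov's inequality and Observation 2.1, with probability at least $1-\delta$ its matching has size at most $(\rho_k+3\delta)m$. The maximum matching has size at least $(1-\delta)m$. The success probability is thus at most $\delta<\varepsilon$, a contradiction. ∎

## 6 Tight Lower Bound for MMF Algorithms

This section proves Theorem 1.3. We place a fixed maximal matching at the start of the stream, so that the first pass learns nothing. The remaining edges form two single-pass instances. We correlate their covers so that they also cover the maximal matching.

*Proof of Theorem 1.3.* Let $a=1/2$ and $b=(1-1/\sqrt2)^2$, so that
$$\sqrt a+\sqrt b=1\qquad\text{and}\qquad a+b=2-\sqrt2.$$

Take two vertex-disjoint copies of Construction 1 with the same indices $J_1,\dots,J_Q$ and independent symbols. In the second copy, use the label $\lambda(\xi)+\chi$ in place of $\lambda(\xi)$; the proof of Lemma 4.2 is unaffected. Put the first side $U$ of the first copy on the left, and the first side $U'$ of the second copy on the right.

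Stream stage $p$ of both copies together. Their union is then a $|\Lambda|$-light, $S$-wide nested instance of depth $1$, with twice as many islands and with side size $m=2K|\Xi|$. By Lemma 4.2, it has a matching of size at least $(1-\delta)m$, and
$$\sum_v y(v)\le(2-\sqrt2+4\delta)m.$$

Begin the stream with the matching $M_0$ that joins each $(\xi,h)\in U$ to $(\xi,h)\in U'$. Property 3 of Lemma 4.1 shows that every edge of $M_0$ is covered. Every later edge has an endpoint in $U\cup U'$, so the greedy algorithm returns exactly $M_0$.

The matching $M_0$ does not depend on any random choice. Once the algorithm's random bits are fixed, it therefore reaches the nested instance in its second pass in a fixed state. From there on it is a single-pass algorithm, and Lemma 3.1 applies with $k=1$.

Fix $K\ge2Q|\Lambda|/\delta^2$, and let $S=\lceil2^{\sqrt{\log n}}\rceil$. For large $n$ the instance has at most $n$ vertices. A dummy coordinate in $\Xi$ and isolated vertices bring it to size $n$, with $m\ge n/4$. For semi-streaming memory, the expected number of exposed output edges is then at most $\delta^2m$.

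With probability at least $1-\delta$, the output thus has size at most $(2-\sqrt2+5\delta)m$, while the maximum matching has size at least $(1-\delta)m$. Taking $\delta$ sufficiently small in terms of $\varepsilon$ completes the proof. ∎
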